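\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{assA}{Assumption (A)}
\newtheorem*{assS}{Assumption (S)}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Imm}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kern}{\mathcal{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title{Spectral multipliers on metabelian and related stratified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a homogeneous sublaplacian on a stratified group $G$ of topological dimension $d$ and homogeneous dimension $Q$. The sharp order $\varsigma(L)$ in the Mihlin-H\"ormander theorem for $L$ lies between $d/2$ and $Q/2$, and was recently found to exceed $d/2$ on some groups. We prove that $\varsigma(L)<2d$ whenever $G$ is metabelian, whatever its step, although $Q$ may be of order $d^2$. If $G$ is the semidirect product of an abelian normal subgroup and a group of step $\kappa$, we prove that $\varsigma(L)<(\kappa+1/2)d$, and that this constant is optimal for every $\kappa$. On free $3$-step groups, and on free metabelian groups of any fixed step at least $3$, we show that $\varsigma(L)/d\to1$ as the number of generators grows.
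\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a stratified Lie group of topological dimension $d$ and homogeneous dimension $Q$, and let $L$ be a homogeneous sublaplacian on $G$. Fix a nonzero $\chi_0\in C_c^\infty(]0,\infty[)$ and set
\[
\|F\|_{MW_2^s}=\sup_{t>0}\|F(t\,\cdot)\chi_0\|_{W_2^s}.
\]
We write $\varsigma(L)$ for the infimum of the $s>1/2$ such that $\|F\|_{MW_2^s}$ controls the weak type $(1,1)$ norm of $F(L)$ and its norm on each $L^p(G)$, $1<p<\infty$. One has
\[
d/2\le\varsigma(L)\le Q/2 .
\]
The upper bound is due to Christ \cite{Ch} and to Mauceri and Meda \cite{MaMe}, and the lower bound to Martini, M\"uller and Nicolussi Golo \cite{MMN}.

M\"uller and Stein \cite{MS} and Hebisch \cite{He} discovered that $\varsigma(L)=d/2$ on the Heisenberg groups. Since then the central question has been whether it is the topological dimension that governs $\varsigma(L)$ in general. The value $d/2$ was obtained by Martini \cite{HR} for Heisenberg-Reiter and related groups, and by Martini and M\"uller \cite{MM14} for further $2$-step groups. Moreover $\varsigma(L)<Q/2$ on all $2$-step groups \cite{MM16}. Very recently, however, Yang \cite{Ya} constructed a $2$-step group on which $\varsigma(L)>d/2$, with a value that depends on Diophantine properties of the coefficients of $L$. A simple general formula is therefore not to be expected.

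Much less is known in higher step. Some special groups are treated in \cite{Mjoint}, and Han and Yang \cite{HY} proved that $\varsigma(L)=d/2$ on the Engel group. Yet it is in high step that the two dimensions differ most: $Q<2d$ in step $2$, while $Q=1+d(d-1)/2$ on the model filiform groups. So the question remains whether $d$ determines at least the order of magnitude of $\varsigma(L)$. We answer it for all \emph{metabelian} groups, that is, groups whose commutator subgroup is abelian.

\begin{thm}\label{thm:meta}
Let $L$ be any homogeneous sublaplacian on a metabelian stratified group of arbitrary step. Then $\varsigma(L)<2d$.
\end{thm}

Thus $\varsigma(L)$ is comparable to $d$, with absolute constants, on all these groups. To our knowledge, the only upper bound previously available in this generality was $Q/2$.

For semidirect products we obtain the best constant. Here a semidirect product is always understood to have dilation-invariant factors.

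\begin{thm}\label{thm:split}
Let $\kappa\ge1$. If $G=A\rtimes H$, with $A$ abelian and $H$ of step $\kappa$, then every homogeneous sublaplacian on $G$ satisfies
\[
\varsigma(L)<(\kappa+1/2)\,d .
\]
The supremum of $\varsigma(L)/d$ over all such $G$ and $L$ equals $\kappa+1/2$. Moreover one of these groups has derived length at most $3$, dimension $d=7\kappa+1$, and a sublaplacian with $\varsigma(L)\ge (d-1)^2/49$.
\end{thm}

The Heisenberg-Reiter, Engel and model filiform groups all fall under the case $\kappa=1$, where the optimal constant is $3/2$. The last assertion shows that Theorem~\ref{thm:meta} does not extend to derived length $3$, with any constant.

Our third result concerns the free metabelian group $M_{r,\ell}$ of step $\ell$ on $r$ generators. Note that $M_{r,3}$ is the free $3$-step nilpotent group, and that all homogeneous sublaplacians on $M_{r,\ell}$ are equivalent under automorphisms.

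\begin{thm}\label{thm:free}
Fix $\ell\ge3$. On $M_{r,\ell}$ one has $\varsigma(L)=d\,(1+O(1/r))$ as $r\to\infty$.
\end{thm}

On these groups $Q/2\sim\ell d/2$, so neither of the classical bounds has the right leading term.

The proofs in \cite{HR,MM14,HY} use detailed information on the eigenfunctions of harmonic or quartic oscillators. Such information is not available here, and we do without it. After a Fourier transform along an abelian normal subgroup, we cut the frequency space into convex cells. Each cell contributes a piece of the kernel that is concentrated on a set whose volume is controlled by the polar of the cell. An entropy bound for semialgebraic sets then counts the cells, with an exponent that does not involve the step of $G$.

The lower bounds come from waves guided along curves. Propagation of this kind, along abnormal curves, has been studied in \cite{Mo,CL,Sa}. Here we use it to produce a large phase with nondegenerate Hessian.

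\section{The general setting}

Let $\fg=\fg_1\oplus\dots\oplus\fg_\ell$ be the Lie algebra of $G$, let $\delta_t$ be the dilations, and put $\fg_{\ge j}=\fg_j\oplus\dots\oplus\fg_\ell$. We fix a Euclidean norm on $\fg$ for which the layers are orthogonal, and a subadditive homogeneous norm $|\cdot|_\delta$ on $G$. We write $\br{v}=1+|v|$, and $|S|$ for the measure of a set $S$. The convolution kernel of $F(L)$ is denoted by $\Kern_{F(L)}$.

Let $\fa\ne\fg$ be a graded abelian ideal, of dimension $n$ and with unit ball $B$. Let $\kappa$ be the step of $\fg/\fa$, and let $\fb$ be a graded complement of $\fa$, of homogeneous dimension $Q_\fb$. The points of $G$ are written as $\exp(u)\exp(x)$ with $u\in\fa$, $x\in\fb$, and $du\,dx$ is a Haar measure. For $x\in\fb$ and $\mu\in\fa^*$ we set
\[
\Ad_x=\Ad(\exp x)|_\fa,\qquad \mu_x=\mu\circ\Ad_x .
\]
We shall work under either of the following assumptions, each of which comes with an exponent $q$.

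\begin{assA}
$\fa=\fg_{\ge\kappa+1}$. In this case $q=Q_\fb+(\kappa+1)n$.
\end{assA}

\begin{assS}
$\fb$ is a subalgebra. In this case $q=Q_\fb+n$.
\end{assS}

Let $k$ be the least dimension of a linear space $\mathcal P$ of polynomial maps from $\fb$ to some Euclidean space with the following property: there is $C$ such that for each $\mu\in\fa^*$ one can find $P\in\mathcal P$ with
\begin{equation}\label{eq:control}
C^{-1}|\mu_x-\mu|\le|P(x)|\le C|\mu_x-\mu|\qquad\text{for all }x\in\fb .
\end{equation}
Taking $P(x)=\mu_x-\mu$ shows that $k\le\dim[\fg,\fa]\le n$. Put $\nu=\kappa\max\{k-1,0\}$.

\begin{thm}\label{thm:general}
Under Assumption \textup{(A)} or \textup{(S)}, every homogeneous sublaplacian on $G$ satisfies $\varsigma(L)\le q/2+\nu$.
\end{thm}

Theorem~\ref{thm:meta} is classical for abelian $G$. Otherwise we take $\fa=\fg_{\ge2}$ and $\kappa=1$, and get $\varsigma(L)\le(\dim\fg_1)/2+2n<2d$. Under Assumption (S) we get $\varsigma(L)\le\kappa(d-n)/2+(\kappa+1/2)n$, which gives the upper bound in Theorem~\ref{thm:split}.

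By \cite[Theorem 4.6]{Mjoint}, as in \cite{HR,MM14}, Theorem~\ref{thm:general} reduces to an estimate for compactly supported multipliers.

\begin{prp}\label{prp:l1}
Assume \textup{(A)} or \textup{(S)}, and let $s>q/2+\nu$. If $F$ is supported in a compact set $K\subseteq\,]0,\infty[$, then
\[
\|\Kern_{F(L)}\|_1\le C_{K,s}\|F\|_{W_2^s}.
\]
\end{prp}

The proof takes up the next two sections. We use Hulanicki's theorem \cite{Hu} that Schwartz multipliers have Schwartz kernels. We also use the standard bound
\begin{equation}\label{eq:standard}
\|(1+|\cdot|_\delta)^N\Kern_{F(L)}\|_2\le C_{K,N}\|F\|_{W_2^{N+1}}
\end{equation}
of \cite[Lemma 1.2]{MaMe}. From real algebraic geometry we need two facts.
\begin{itemize}
\item[(G1)] A semialgebraic family of nonempty sets has a semialgebraic choice function, and semialgebraic maps do not increase dimension \cite{vdD}.
\item[(G2)] Suppose that the members of a semialgebraic family lie in a fixed ball and have dimension at most $j$. Then for $0<\rho\le1$ each of them is covered by $C\rho^{-j}$ balls of radius $\rho$, where $C$ depends only on the family \cite[Chapter 5]{YC}.
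\end{itemize}

The following bound for $k$ is often much better than $n$.

\begin{lem}\label{lem:k}
Under Assumption \textup{(A)}, $k\le(1+\dim\fb)N_\fb$, where $N_\fb$ is the dimension of the space of polynomials on $\fb$ of weighted degree at most $\ell-\kappa-1$.
\end{lem}

\begin{proof}
Let $b=\dim\fb$. For fixed $\mu$, the unit vectors $(\mu_x-\mu)/|\mu_x-\mu|$ form a set $Z$ of dimension at most $b$. By (G2), $Z$ has a $\rho$-net with at most $C\rho^{-b}$ points, uniformly in $\mu$.

Let $\Pi:\fa^*\to\R^{b+1}$ have independent rows, uniformly distributed in $B$. Then $\|\Pi\|\le c:=\sqrt{b+1}$, and a given unit vector $z$ satisfies $|\Pi z|\le2c\rho$ with probability $O(\rho^{b+1})$. For a small $\rho$ independent of $\mu$, some $\Pi$ therefore satisfies $|\Pi z|\ge c\rho$ on all of $Z$. Thus \eqref{eq:control} holds with $P(x)=\Pi(\mu_x-\mu)$, whose components have weighted degree at most $\ell-\kappa-1$.
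\end{proof}

\section{A weighted Plancherel estimate}

For a function $f$ on $G$, let
\[
f^\mu(x)=\int_\fa f(\exp(u)\exp(x))\,e^{-i\mu(u)}\,du .
\]
If $Y\in\fa$, the right-invariant field defined by $Y$ acts on $f^\mu(x)$ as multiplication by $i\mu(Y)$. The left-invariant one acts as multiplication by $i\mu_x(Y)$. Moreover $(F(L)f)^\mu=F(L^\mu)f^\mu$ for almost all $\mu$, where $L^\mu$ is the image of $L$ in the representation on $L^2(\fb)$ induced by the character $e^{i\mu}$. For a bounded function $\psi$ on $\fa^*$, we define $\psi(\mathbf U)$ by $(\psi(\mathbf U)f)^\mu=\psi(\mu)f^\mu$. This operator commutes with $F(L)$ and with multiplication by functions of $x$.

Fix $R\ge2$ and let $X_R=\delta_R\{x\in\fb:|x|\le1\}$. To each $\mu\in\fa^*$ we attach a norm on $\fa^*$ and a convex body in $\fa$:
\[
\|v\|_\mu=\sup_{x\in X_R}\frac{|v_x|}{\br{\mu_x}},
\qquad
\Sigma_\mu=\conv\bigcup_{x\in X_R}\frac{\Ad_xB}{\br{\mu_x}} .
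\]
The unit ball of $\|\cdot\|_\mu$ is the polar $\Sigma_\mu^\circ$. By John's theorem, $|\Sigma|\,|\Sigma^\circ|\sim1$ for all symmetric convex bodies $\Sigma\subseteq\fa$. From the definition we see that $\|\mu\|_\mu\le1$, and that
\begin{equation}\label{eq:slow}
\|\mu'-\mu\|_\mu\le\tfrac12\quad\Longrightarrow\quad
\tfrac12\br{\mu_x}\le\br{\mu'_x}\le\tfrac32\br{\mu_x}\quad\text{for all }x\in X_R .
\end{equation}
Hence these norms form a slowly varying metric in H\"ormander's sense, uniformly in $R$. The key point is a bound for the volume of this metric.

\begin{lem}\label{lem:entropy}
If $1\le\Lambda\le R$, then
\[
\int_{|\mu|\le\Lambda}|\Sigma_\mu|\,d\mu\le C\Lambda^{2n}R^{\nu}(\log R)^{n+1}.
\]
\end{lem}

\begin{proof}
For $P\in\mathcal P$, define $\Sigma(P)$ like $\Sigma_\mu$, with $\br{P(x)}$ in place of $\br{\mu_x}$. Fix a Euclidean norm on $\mathcal P$. If $|\mu|\le\Lambda$ and $P$ is as in \eqref{eq:control}, then $\br{\mu_x}$ and $\br{P(x)}$ agree up to a factor $C\Lambda$, and $\|P\|\lesssim\Lambda$. Also $\sup_{X_R}|P|\lesssim R^C\|P\|$. At the cost of a constant factor we may thus suppose that $P=0$, or that $\|P\|$ is one of $O(\log R)$ powers of $2$.

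Let $Y_1,\dots,Y_n$ be an orthonormal basis of $\fa$. Among the vectors $\Ad_xY_j/\br{P(x)}$ with $x\in X_R$, choose $n$ whose determinant has maximal modulus, and call $x_1,\dots,x_n$ the corresponding points. By Cramer's rule, every other vector of this family is a combination of the chosen ones with coefficients in $[-1,1]$. So $\Sigma(P)$ is comparable, up to constant dilations, to
\begin{equation}\label{eq:fekete}
\frac{\Ad_{x_1}B}{\br{P(x_1)}}+\dots+\frac{\Ad_{x_n}B}{\br{P(x_n)}} .
\end{equation}
By (G1) the $x_i$ can be taken semialgebraic in $(P,R)$. For fixed $R$ and $\|P\|$, the tuples $(\delta_{1/R}x_1,\dots,\delta_{1/R}x_n)$ then range over a bounded set of dimension at most $\max\{k-1,0\}$. By (G2) this set is covered by $O(R^\nu)$ balls of radius $R^{-\kappa}$.

Suppose that $x,x'\in X_R$ and $|\delta_{1/R}(x-x')|\lesssim R^{-\kappa}$. Then the $\fb$-coordinate of $\delta_{1/R}(\exp(-x)\exp(x'))$ is $O(R^{-\kappa})$. All weights in $\fb$ are at most $\kappa$, so the $\fb$-coordinate $y$ of $\exp(-x)\exp(x')$ is $O(1)$. As $\fa$ is abelian, $\Ad_{x'}=\Ad_x\Ad_y$, and so $\Ad_{x'}B$ and $\Ad_xB$ are comparable. Finally, each $\br{P(x_i)}$ lies in one of $O(\log R)$ dyadic intervals.

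We have thus found $O(R^\nu(\log R)^{n+1})$ bodies $\Sigma$ of the form \eqref{eq:fekete} such that each $\mu$ with $|\mu|\le\Lambda$ satisfies $(C\Lambda)^{-1}\Sigma\subseteq\Sigma_\mu\subseteq C\Lambda\Sigma$ for one of them. Since $\mu\in\Sigma_\mu^\circ\subseteq C\Lambda\Sigma^\circ$, the $\mu$ associated with a given $\Sigma$ contribute at most $(C\Lambda)^{2n}|\Sigma|\,|\Sigma^\circ|\lesssim\Lambda^{2n}$ to the integral.
\end{proof}

The next lemma is obtained by averaging over dilations; compare \cite{Ch} and \cite[Lemma 2.2]{Ya}.

\begin{lem}\label{lem:plancherel}
If $F$ is bounded and supported in a compact set $K\subseteq\,]0,\infty[$, then
\[
\int_{|\mu|\le\Lambda}|\Sigma_\mu|\,\|\Kern_{F(L)}^\mu\|_2^2\,d\mu
\le C_K\|F\|_2^2\int_{|\mu|\le2^\ell\Lambda}|\Sigma_\mu|\,d\mu .
\]
\end{lem}

\begin{proof}
Let $W(\mu)=|\Sigma_\mu|$ for $|\mu|\le2^\ell\Lambda$, and $W(\mu)=0$ otherwise. Let $1\le t\le2$. Since $\delta_t\Ad_x=\Ad_{\delta_tx}\delta_t$ and $\delta_tX_R\supseteq X_R$, we have $\delta_t\Sigma_{\mu\circ\delta_t}\supseteq c\Sigma_\mu$. Hence the left-hand side is at most a constant times
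\[
\int W(\mu\circ\delta_t)\,\|\Kern^\mu_{F(L)}\|_2^2\,d\mu
=t^{-Q}\int W(\mu)\,\|\Kern^\mu_{F(t^{-2}L)}\|_2^2\,d\mu .
\]
Let $\sigma_\mu$ be the spectral measure of the vector $\Kern^\mu_{e^{-L}}$ for $L^\mu$. Its mass is bounded uniformly in $\mu$, because the heat kernel is a Schwartz function. Moreover
\[
\|\Kern^\mu_{F(t^{-2}L)}\|_2^2=\int|F(t^{-2}\lambda)|^2e^{2\lambda}\,d\sigma_\mu(\lambda).
\]
The integral of this quantity over $t\in[1,2]$ is at most $C_K\|F\|_2^2$.
\end{proof}

\section{Localization of the kernel}

Fix a small $\eps>0$. For $T\ge1$ put $\Lambda=T^\eps$ and $R=C_1T\Lambda$. Here $C_1\ge2^{\ell+3}$ is so large that every $g$ with $|g|_\delta\le(T+1)\Lambda$ has its $\fb$-coordinate in $X_R$. In powers $\Lambda^C$ the exponent depends only on the group. We write $O(T^{-\infty})$ for a quantity that is $O(T^{-N})$ for every $N$.

By \eqref{eq:slow} and \cite[Theorem 1.4.10]{Ho}, there is a smooth partition of unity $(\psi_i)$ on $\fa^*$, subordinate to boundedly overlapping cells $\mu_i+\frac12\Sigma_i^\circ$, where $\Sigma_i=\Sigma_{\mu_i}$. The derivatives of $\psi_i$ of each order are uniformly bounded when measured in $\|\cdot\|_{\mu_i}$. Consequently
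\begin{equation}\label{eq:tail}
\int_{\fa\setminus\Lambda\Sigma_i}|\check\psi_i(u)|\,du=O(T^{-\infty}).
\end{equation}
Let $I$ index the cells that meet $\{|\mu|\le\Lambda\}$. By \eqref{eq:slow} with $x=0$, these cells lie in $\{|\mu|\le6\Lambda\}$. The integral of $|\Sigma_\mu|$ over each cell is comparable to $1$, so Lemma~\ref{lem:entropy} gives
\begin{equation}\label{eq:count}
\#I\lesssim\Lambda^CT^\nu .
\end{equation}

For $i\in I$ let $\Omega_i=\{x\in X_R:\br{(\mu_i)_x}\le7\Lambda\}$. Then $0\in\Omega_i$, and
\begin{equation}\label{eq:omega}
\Ad_xB\subseteq7\Lambda\Sigma_i\qquad\text{for }x\in\Omega_i .
\end{equation}
Call a product $g_1\cdots g_j$ \emph{admissible} for $i$ if $j\le T+1$, if $|g_l|_\delta\le\Lambda$ for all $l$, and if every partial product $h_l=g_1\cdots g_l$ has its $\fb$-coordinate in $\Omega_i$. We let $h_0$ be the identity.

\begin{lem}\label{lem:volume}
For each $i\in I$ there is a set $S_i\subseteq G$ with $|S_i|\lesssim\Lambda^CT^q|\Sigma_i|$ that contains $\exp(u)h$ for all $u\in\Lambda\Sigma_i$ and all admissible products $h$.
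\end{lem}

\begin{proof}
Under Assumption (S), the $\fa$-coordinate of $g_1\cdots g_j$ is $\sum_l\Ad(h_{l-1})u_l$, where $u_l=O(\Lambda^\ell)$ is the $\fa$-coordinate of $g_l$. By \eqref{eq:omega} we can take $S_i=\{x\in X_R,\ u\in C\Lambda^CT\Sigma_i\}$.

Under Assumption (A) we use the generator $\sD$ of the dilations, which acts on $\fg_j$ as multiplication by $j$. Let
\[
w(g)=\frac{d}{dt}\Big|_{t=1}(\delta_tg)g^{-1}\in\fg .
\]
Then $w(gh)=w(g)+\Ad(g)w(h)$ and $w(\delta_tg)=\delta_tw(g)$. Differentiating the identity $\delta_t\Ad(g)=\Ad(\delta_tg)\delta_t$ gives
\[
M_g:=\Ad(g)\,\sD\Ad(g)^{-1}=\sD-\ad w(g).
\]
For $u\in\fa$ it follows that
\begin{equation}\label{eq:affine}
w(\exp(u)h)=w(h)+M_hu .
\end{equation}
Let $\pi$ be the projection onto $\fa$ along $\fb$, and define
\[
S_i=\{g=\exp(u)\exp(x):\ x\in X_R,\ \pi w(g)\in C\Lambda^CT^{\kappa+1}\Sigma_i\}.
\]
Since $\det M_h|_\fa=\det\sD|_\fa\ge1$, the bound for $|S_i|$ follows from \eqref{eq:affine}.

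Let $h=g_1\cdots g_j$ be admissible. We claim that, for $1\le m\le\kappa+1$ and $0\le l\le j$,
\[
\pi\Ad(h_l)Y\in C\Lambda^CT^{\kappa+1-m}\Sigma_i\qquad\text{if }Y\in\fg_{\ge m},\ |Y|\le1 .
\]
For $m=\kappa+1$ this is \eqref{eq:omega}. To pass from $m+1$ to $m$, write
\[
\Ad(h_l)Y=Y+\sum_{l'\le l}\Ad(h_{l'-1})\bigl(\Ad(g_{l'})Y-Y\bigr),
\]
and note that $\Ad(g_{l'})Y-Y$ lies in $\fg_{\ge m+1}$ and has norm $O(\Lambda^\ell)$. This proves the claim. Applying it with $m=1$ to $w(h)=\sum_l\Ad(h_{l-1})w(g_l)$, we get $\pi w(h)\in C\Lambda^CT^{\kappa+1}\Sigma_i$.

In view of \eqref{eq:affine}, it remains to show that $M_h\Sigma_i\subseteq CR^\kappa\Sigma_i$. For $x\in X_R$ we have $M_h\Ad_x=\Ad_xM_g$ on $\fa$, where $g=\exp(-x)h$ satisfies $|g|_\delta\lesssim R$. Only the components of $w(g)$ of weight at most $\kappa$ act on $\fa$. Hence $\|M_g|_\fa\|\lesssim R^\kappa$, and the inclusion follows from the definition of $\Sigma_i$.
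\end{proof}

As in the functional calculus of Dixmier and Hulanicki (see \cite{Hu}), we shall expand the multiplier in powers of the unitary operator $V=\exp(ie^{-L})$. Its kernel is the sum of a Dirac mass and a Schwartz function. Fix $\chi\in C_c^\infty(]0,\infty[)$, and let $K_j$ be the kernel of $V^j\chi(L)$ for $j\in\Z$.

\begin{lem}\label{lem:local}
Uniformly for $|j|\le T$ and $i\in I$,
\[
\Bigl\|K_j-\sum_{i'\in I}\psi_{i'}(\mathbf U)K_j\Bigr\|_2=O(T^{-\infty}),\qquad
\|\psi_i(\mathbf U)K_j\|_{L^2(G\setminus S_i)}=O(T^{-\infty}).
\]
\end{lem}

\begin{proof}
The norm $\|K_j\|_2$ does not depend on $j$, and $K_j=K_j*\phi=\phi*K_j$ for a fixed Schwartz function $\phi$. So each left- or right-invariant derivative of $K_j$ is bounded in $L^2$, uniformly in $j$. In particular
\begin{equation}\label{eq:confine}
\iint\bigl(\br{\mu}+\br{\mu_x}\bigr)^{2N}|K_j^\mu(x)|^2\,dx\,d\mu\le C_N .
\end{equation}
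This gives the first assertion. Together with \eqref{eq:slow}, it also gives
\begin{equation}\label{eq:forbidden}
\|1_{X_R\setminus\Omega_i}(x)\,\psi_i(\mathbf U)K_j\|_2=O(T^{-\infty}).
\end{equation}

We may suppose $j\ge0$, since for $j<0$ one uses $V^{-1}$. Let $K_0'$ be the restriction of $K_0$ to $\{|g|_\delta\le\Lambda\}$, and let $V'$ be obtained by restricting the kernel of $V$ to the same ball. Then $\|K_0-K_0'\|_2$ and $\|V-V'\|_{2\to2}$ are $O(T^{-\infty})$. Define
\[
f_0=1_{\Omega_i}(x)K_0',\qquad f_{j+1}=1_{\Omega_i}(x)V'f_j .
\]
For $j\le T$, the function $f_j$ is supported on admissible products and $\|f_j\|_2\lesssim1$. For $j<T$, the function $V'f_j$ vanishes when $x\notin X_R$.

Let $e_j=\|\psi_i(\mathbf U)(K_j-f_j)\|_2$. As $V$ is unitary and commutes with $\psi_i(\mathbf U)$,
\[
\|\psi_i(\mathbf U)(K_{j+1}-V'f_j)\|_2\le e_j+O(T^{-\infty}).
\]
The function $\psi_i(\mathbf U)(K_{j+1}-f_{j+1})$ agrees with the one just estimated, except where $x\in X_R\setminus\Omega_i$. There it equals $\psi_i(\mathbf U)K_{j+1}$. By \eqref{eq:forbidden} we get $e_{j+1}\le e_j+O(T^{-\infty})$, and likewise $e_0=O(T^{-\infty})$. Hence $e_j=O(T^{-\infty})$ for all $j\le T$.

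Finally, $\psi_i(\mathbf U)f_j$ is the integral of the left translates of $f_j$ by $\exp(u)$ against $\check\psi_i(u)\,du$. By \eqref{eq:tail} and Lemma~\ref{lem:volume}, its norm in $L^2(G\setminus S_i)$ is $O(T^{-\infty})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:l1}]
Choose $\chi=1$ on $K$. Expand the function $z\mapsto F(-\log z)$, extended by zero, in a Fourier series on $[-\pi,\pi]$. This yields
\[
F(\lambda)=\chi(\lambda)\sum_{j\in\Z}c_j\exp(ije^{-\lambda}),\qquad
\sum_j\br{j}^{2s}|c_j|^2\lesssim\|F\|_{W_2^s}^2 .
\]
For $T=2,4,8,\dots$ let $F_T$ be the part of this sum with $T/2<|j|\le T$, and let $F_1$ be the rest. Normalize $\|F\|_{W_2^s}=1$, so that $\|F_T\|_2\lesssim T^{-s}$.

By \eqref{eq:standard}, the integral of $|\Kern_{F_T(L)}|$ over $\{|g|_\delta>T\Lambda\}$ is $O(T^{-\infty})$. The complementary ball has volume polynomial in $T$, so on it the errors in Lemma~\ref{lem:local} are negligible in $L^1$ too. By the Cauchy-Schwarz inequality and Lemma~\ref{lem:volume},
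\begin{align*}
\|\Kern_{F_T(L)}\|_1
&\le\sum_{i\in I}|S_i|^{1/2}\,\|\psi_i(\mathbf U)\Kern_{F_T(L)}\|_2+O(T^{-\infty})\\
&\lesssim\Lambda^CT^{q/2}(\#I)^{1/2}
\Bigl(\int_{|\mu|\le6\Lambda}|\Sigma_\mu|\,\|\Kern^\mu_{F_T(L)}\|_2^2\,d\mu\Bigr)^{1/2}+O(T^{-\infty}).
\end{align*}
By \eqref{eq:count} and Lemmas~\ref{lem:entropy} and~\ref{lem:plancherel}, this is $O(T^{q/2+\nu-s+C\eps})$. For small $\eps$ the sum over $T$ converges.
\end{proof}

\section{A method for lower bounds}

From now on $\chi\in C_c^\infty(\R)$ takes values in $[0,1]$, the parameter $T$ is large, and $F_T(\lambda)=e^{-iT\lambda}\chi(\lambda)$. Norms without a subscript and inner products are those of $L^2(\fb)$, and $D=-i\partial$.

\begin{lem}\label{lem:duality}
Let $\varphi\in C_c^\infty(\fb)$ and let $\Theta\subseteq\R^n$ be a ball. For all large $T$, let $\mu_T:\Theta\to\fa^*$ be smooth and injective, with values in a fixed bounded set and with Jacobian at least $T^{-C}$ in modulus. Suppose that there are $g^\theta\in L^2(\fb)$, depending on $T$, such that $\int_\Theta\|g^\theta\|^2d\theta\lesssim1$ and
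\begin{gather}
\Bigl|\int_\Theta\br{F_T(L^{\mu_T(\theta)})\varphi,g^\theta}\,d\theta\Bigr|\gtrsim1,\label{eq:pairing}\\
\sup_{u\in\fa,\,x\in\fb}\Bigl|\int_\Theta e^{i\mu_T(\theta)(u)}g^\theta(x)\,d\theta\Bigr|\lesssim T^{-a}.\label{eq:sup}
\end{gather}
Then $\varsigma(L)\ge a$.
\end{lem}

\begin{proof}
Take a Schwartz function $f$ on $G$ with $f^\mu=\varphi$ on the given bounded set. Let $g(u,x)$ be the integral in \eqref{eq:sup}. Then \eqref{eq:pairing} says that $|\int_G F_T(L)f\,\bar g|\gtrsim1$, and $\|g\|_{L^2(G)}\lesssim T^C$ by Plancherel's theorem. If $s>\varsigma(L)$ and $1<p<2$, then $\|F_T(L)f\|_p\lesssim T^s$. Therefore
\[
1\lesssim T^s\|g\|_{p'}\lesssim T^{s-a(1-2/p')+2C/p'} .
\]
Let $T\to\infty$ and then $p\to1$.
\end{proof}

The Fourier transform of $\rho\mapsto F_T(\rho^2)$ has $L^1$ norm $O(T^{-\infty})$ outside $[-C_0T,C_0T]$, where $C_0$ depends only on $\chi$. By finite propagation speed for the wave equation, we may thus alter the coefficients of $L^{\mu_T(\theta)}$ in \eqref{eq:pairing} at control distance greater than $(C_0+1)T$ from the origin.

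The estimate \eqref{eq:sup} will come from a familiar form of stationary phase.

\begin{lem}\label{lem:phase}
Let $\Psi$ range over a compact family of smooth real functions whose Hessians have rank at least $m$ on a fixed compact set. Let $\lambda\ge1$, and let $b$ be supported in that set, with $|\partial^\gamma b|\lesssim\lambda^{|\gamma|/2}$ for $|\gamma|\le m+1$. Then, uniformly in $\xi$,
\[
\Bigl|\int e^{i\lambda\Psi(\theta)+i\xi\cdot\theta}\,b(\theta)\,d\theta\Bigr|\lesssim\lambda^{-m/2}.
\]
\end{lem}

\begin{proof}
Use a partition of unity, rotate, and freeze all but $m$ variables. We may then assume that $\nabla\Psi$ is bi-Lipschitz on the support of $b$, and absorb the linear term into $\Psi$. The operator $(1+\lambda|\nabla\Psi|^2)^{-1}(1-i\nabla\Psi\cdot\nabla)$ fixes $e^{i\lambda\Psi}$. After $m+1$ integrations by parts with it, the integrand is $O((1+\lambda^{1/2}|\nabla\Psi|)^{-m-1})$.
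\end{proof}

The bounds for the amplitude will follow from energy estimates. Let $H_*=-\sum_jZ_j^2$ be the image of a sublaplacian in a unitary representation of a stratified group. For even $N$, let $\mathcal H^N$ be the domain of $H_*^{N/2}$, with graph norm $\|\cdot\|_{(N)}$. This norm is equivalent to the sum of the norms $\|Z_{j_1}\cdots Z_{j_l}f\|$ with $0\le l\le N$ \cite{HN}.

Let $H=H_\theta$ be symmetric operators, depending on $T$ and smoothly on $\theta$, such that
\begin{equation}\label{eq:close}
\|H-H_*\|_{\mathcal H^{N+2}\to\mathcal H^N}\le C_N\eps .
\end{equation}
A finite set $\mathcal G$ of differential operators in $(\theta,x)$ is called \emph{slow} if each iterated commutator $[\Gamma_1,[\dots,[\Gamma_l,H]]]$, with $l\ge1$ and $\Gamma_i\in\mathcal G$, acts at fixed $\theta$ and has norm $O(1/T)$ from $\mathcal H^{N+2}$ to $\mathcal H^N$. Let $\|\psi\|_{(j,N)}$ be the supremum of $\|\Gamma_1\cdots\Gamma_l\psi\|_{(N)}$ over $\theta$ and over all words of length $0\le l\le j$ in $\mathcal G$.

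\begin{lem}\label{lem:energy}
Let $\mathcal G$ be slow, and let $\eps$ be small in terms of $j$ and $N$. If $i\partial_\tau\psi=H\psi+f$, then
\[
\sup_{0\le\tau\le T}\|\psi(\tau)\|_{(j,N)}\lesssim\|\psi(0)\|_{(j,N+2j)}+T\sup_{0\le\tau\le T}\|f(\tau)\|_{(j,N+2j)},
\]
with a constant independent of $\eps$ and $T$.
\end{lem}

\begin{proof}
By \eqref{eq:close} and a Neumann series, $1+H$ is an isomorphism from $\mathcal H^{N'+2}$ onto $\mathcal H^{N'}$ for all even $N'\le N+2j$. Hence $H$ is selfadjoint and $e^{-i\tau H}$ is bounded on these $\mathcal H^{N'}$, uniformly in $\tau$. Duhamel's formula gives the case $j=0$.

In general, $(i\partial_\tau-H)\Gamma_1\cdots\Gamma_j\psi$ is the sum of $\Gamma_1\cdots\Gamma_jf$ and of iterated commutators applied to shorter words in $\psi$. The $\mathcal H^N$ norm of the latter terms is $O(T^{-1}\|\psi\|_{(j-1,N+2)})$. Duhamel's formula and induction on $j$ complete the proof.
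\end{proof}

In each application only finitely many $j$ and $N$ are needed, and they depend only on the group.

\section{Sharpness for semidirect products}

Fix integers $r\ge1$ and $h\ge\kappa\ge1$. Let $J$ be the jet group with coordinates $x=(z,y_0,\dots,y_{\kappa-1})$, where $z\in\R$ has weight $1$ and $y_j\in\R^r$ has weight $\kappa-j$. Its first layer is spanned by
\[
X=\partial_z+\sum_{j=0}^{\kappa-2}y_{j+1}\cdot\nabla_{y_j}
\]
and the components of $Y=\nabla_{y_{\kappa-1}}$. The group $J$ is metabelian of step $\kappa$. Its left translations are generated by the translations in $z$ and by the maps $y_j\mapsto y_j+p^{(j)}(z)$, where $p:\R\to\R^r$ is a polynomial of degree less than $\kappa$. Hence the space of polynomials
\[
\mathcal V=\{c|y_0|^2+p(z)\cdot y_0+\tilde p(z):\ c\in\R,\ \deg p\le h,\ \deg\tilde p\le2h\}
\]
is invariant under left translations and dilations.

Let $\fa=\mathcal V^*$ and $G=\fa\rtimes J$. The evaluation $U$ at the identity is mapped by $\Ad_x$ to the evaluation at $x$, so it generates $\fa$ as a module. Thus $G$ is stratified, with first layer spanned by $X,Y,U$. It has derived length at most $3$, and
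\[
d=r(h+\kappa+1)+2h+3 .
\]
Take $L=-X^2-|Y|^2-U^2$. For $P\in\mathcal V=\fa^*$ we have $L^P=-X^2-|Y|^2+P^2$.

\begin{prp}\label{prp:split}
On this group, $\varsigma(L)\ge(\kappa+1/2)\,r(h-\kappa+1)$.
\end{prp}

Letting $r,h\to\infty$ shows that the constant in Theorem~\ref{thm:split} is optimal. The choice $r=1$, $h=2\kappa-1$ gives the last assertion of that theorem.

\begin{proof}
\emph{The straight guide.} The operator $-X^2-|Y|^2+(\sigma+|y_0|^2)^2$ commutes with $D_z$. Let $E(\zeta,\sigma)\ge0$ be the bottom of the spectrum of its fibre at $D_z=\zeta$. The function $E-\zeta^2-\sigma^2$ is an infimum of affine functions. So $E$ is locally Lipschitz and almost everywhere differentiable. Also $E-\sigma^2$ is nondecreasing in $\sigma$.

The components of $y_j$ and $\nabla_{y_j}$ belong to the Lie algebra generated by $X$, $Y$ and $\sigma+|y_0|^2$. Hence $D_z$ is a polynomial in these operators, and $|\zeta|\le C_\sigma(1+E(\zeta,\sigma))^C$. In particular $E(\cdot,\sigma)$ is never constant. We can therefore choose a point of differentiability $(\zeta_*,\sigma_*)$, with $\sigma_*>0$, at which
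\[
v_1=\partial_\zeta E\ne0,\qquad v_2=\partial_\sigma E>0 .
\]
Let $H_*$ be the operator with $\sigma=\sigma_*$, and put
\begin{gather*}
E_*=E(\zeta_*,\sigma_*),\qquad V_1=-2iX,\qquad V_2=2(\sigma_*+|y_0|^2),\\
\Delta(f)=\|(H_*-E_*)f\|+\|(D_z-\zeta_*)f\| .
\end{gather*}
In the sense of quadratic forms,
\[
H_*+tV_1+t^2\ge E(D_z+t,\sigma_*),\qquad H_*+tV_2+t^2\ge E(D_z,\sigma_*+t).
\]
As $t\to0$, the right-hand sides are at least $E_*+tv_i-o(t)-C|D_z-\zeta_*|$, for $i=1,2$ respectively. Use both signs of $t$ and polarize. For every $\delta>0$ we obtain
\begin{equation}\label{eq:velocity}
|\br{(V_i-v_i)f,f'}|\lesssim\delta+C_\delta(\Delta(f)+\Delta(f'))\qquad\text{if }\|f\|,\|f'\|\lesssim1 .
\end{equation}

Fix $\chi$ equal to $1$ near $E_*$; this fixes $C_0$. We now choose small numbers $\delta$, $\eta$, $\eps$, $1/T$, each small in terms of the preceding ones. Until the last step, implicit constants do not depend on them. The point $(\zeta_*,E_*)$ lies in the joint spectrum of $(D_z,H_*)$. Hence, by density, there is $\varphi\in C_c^\infty(J)$, depending on $\eta$, with
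\[
\|\varphi\|=1,\quad\|\varphi\|_{(6)}\lesssim1,\quad
\|(H_*-E_*)\varphi\|_{(2)}+\|(D_z-\zeta_*)\varphi\|_{(2)}\le\eta .
\]

\emph{Bending the guide.} Let $\theta=(c,\pi_0,\dots,\pi_h,q_0,\dots,q_{2h})$, with $\pi_j\in\R^r$ and $|\theta|\le\eps$. Define $\mu_T(\theta)=P_\theta\in\mathcal V$ by
\begin{gather*}
p(z)=\sum_{j<\kappa}\pi_jz^j+T^\kappa\sum_{j=\kappa}^h\pi_j(z/T)^j,\\
P_\theta=\sigma_*+(1+c)|y_0-p(z)|^2+\sum_{j=0}^{2h}q_j(z/T)^j .
\end{gather*}
This map is triangular and satisfies the hypotheses of Lemma~\ref{lem:duality}. In the operator $L^{P_\theta}$ we replace each $(z/T)^j$ by $b_j(z/T)$, where $b_j\in C_c^\infty(\R)$ and $b_j(t)=t^j$ for $|t|\le C_0+|v_1|+1$. Call the result $\tilde L$, and let $a^\theta(\tau)=e^{-i\tau\tilde L}\varphi$.

With the modified $p$, the substitution $y_j\mapsto y_j+p^{(j)}(z)$ is unitary. It turns $a^\theta$ into a solution $\psi$ of $i\partial_\tau\psi=H\psi$, where
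\[
H=-\Bigl(X-\sum_{j=\kappa}^hb_j^{(\kappa)}(z/T)\,\pi_j\cdot Y\Bigr)^2-|Y|^2
+\Bigl(\sigma_*+(1+c)|y_0|^2+\sum_{j=0}^{2h}q_jb_j(z/T)\Bigr)^2 .
\]
This operator satisfies \eqref{eq:close}. The set $\mathcal G$ consisting of $z/T$ and the components of $T^{-1}D_\theta$ is slow. The commutator $[H,D_z]$ has norm $O(\eps/T)$ from $\mathcal H^{N+2}$ to $\mathcal H^N$. For fixed $\varphi$, the datum $\psi(0)$ is $\varphi+O(\eps)$ in $C_c^\infty$, with bounded $\theta$-derivatives.

Apply Lemma~\ref{lem:energy} to $\psi$, to $(H-E_*)\psi$ and to $(D_z-\zeta_*)\psi$, the last with source $[D_z,H]\psi$. For $0\le\tau\le T$ this gives
\[
\|\psi\|_{(1,4)}\lesssim1,\qquad
\|(H-E_*)\psi\|_{(1,0)}+\|(D_z-\zeta_*)\psi\|_{(1,0)}\lesssim\eta .
\]
Therefore $\|f\|_{(2)}\lesssim1$ and $\Delta(f)\lesssim\eta$ for $f=\psi$ and for $f=\Gamma\psi$, $\Gamma\in\mathcal G$. For bounded linear combinations of these vectors, the right-hand side of \eqref{eq:velocity} is $O(\delta)$.

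\emph{Transport.} Let $f_1=T^{-1}(z-v_1\tau)\psi$. As operators from $\mathcal H^2$ to $L^2$ we have $i[H,z]=V_1+O(\eps)$. Hence
\[
T\partial_\tau\|f_1\|^2=2\operatorname{Re}\br{(V_1-v_1)\psi,f_1}+O(\eps)=O(\delta),
\]
and $\|f_1\|\lesssim\delta^{1/2}$ for $0\le\tau\le T$. Next, for $0\le j\le2h$, let
\[
f_2=\Bigl(T^{-1}D_{q_j}+v_2\int_0^{\tau/T}(v_1t)^j\,dt\Bigr)\psi .
\]
Since $i[H,D_{q_j}]=-b_j(z/T)V_2+O(\eps)$, we get
\[
T\partial_\tau\|f_2\|^2=2\operatorname{Re}\br{(v_2b_j(v_1\tau/T)-V_2b_j(z/T))\psi,f_2}+O(\eps).
\]
Replacing $b_j(z/T)$ by $b_j(v_1\tau/T)$ costs $O(\|f_1\|\,\|V_2f_2\|)=O(\delta^{1/2})$. What remains is $O(\delta)$ by \eqref{eq:velocity}. The substitution above does not depend on $q=(q_0,\dots,q_{2h})$. So, writing $a^\theta=a^\theta(T)$, we obtain
\begin{equation}\label{eq:moments}
\|(T^{-1}D_{q_j}+\gamma_j)a^\theta\|\lesssim\delta^{1/4},\qquad\gamma_j=v_2\int_0^1(v_1t)^j\,dt .
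\end{equation}

\emph{The test function.} The matrix $(\gamma_{i+j})_{\kappa\le i,j\le h}$ is positive definite, because $v_1\neq0$ and $v_2>0$. Let $\mathcal W\subseteq\R^{2h+1}$ be a compact neighbourhood of $\gamma$ on which $(w_{i+j})_{\kappa\le i,j\le h}$ stays positive definite. Take a smooth $\xi$, with $0\le\xi\le1$, supported in the interior of $\mathcal W$ and equal to $1$ near $\gamma$. These choices do not depend on $\delta$. Take a real $m\in C_c^\infty(\{|\theta|<\eps\})$ with $\int m^2=1$, and set
\[
g=m\,\xi(-D_q/T)(ma).
\]
By \eqref{eq:moments} and Chebyshev's inequality, $\int\br{a^\theta,g^\theta}\,d\theta\ge3/4$. Since $\|(1-\chi(\tilde L))a^\theta\|\lesssim\eta$, the bound \eqref{eq:pairing} holds.

Now fix $\delta,\eta,\eps$ and let $\pi'=(\pi_\kappa,\dots,\pi_h)$. We have $|\partial_{\pi'}p^{(j)}|\lesssim T^\kappa$. Lemma~\ref{lem:energy}, the Sobolev embedding on $J$ and the chain rule then give
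\[
|\partial_{\pi'}^\beta a^\theta(x)|\lesssim T^{\kappa|\beta|}
\]
up to the required order. The same holds for $g$, as $\xi(-D_q/T)$ is uniformly bounded on $L^\infty$.

Given $u\in\mathcal V^*$, put $w_j=T^{-1}u((z/T)^j)$. The phase in \eqref{eq:sup} is
\[
u(P_\theta)=Tq\cdot w+(1+c)\,T^{2\kappa+1}\sum_{i,j=\kappa}^hw_{i+j}\,\pi_i\cdot\pi_j+\cdots,
\]
where the omitted terms are independent of $q$ and affine in $\pi'$. If $w\notin\mathcal W$, the integral in $q$ is $O(T^{-\infty})$, because $\xi(D_q/T)(me^{iTq\cdot w})=O(T^{-\infty})$. If $w\in\mathcal W$, we apply Lemma~\ref{lem:phase} in the $r(h-\kappa+1)$ variables $\pi'$, with $\lambda=T^{2\kappa+1}$. This proves \eqref{eq:sup} with the exponent $(\kappa+1/2)r(h-\kappa+1)$, and Lemma~\ref{lem:duality} applies.
\end{proof}

\section{Free metabelian groups}

Let $G=M_{r,\ell}$ with $\ell\ge3$, and take $\fa=\fg_{\ge2}$ and $\fb=\R^r$. For $2\le j\le\ell$ one has $\dim\fg_j=(j-1)\binom{r+j-2}{j}$ \cite{Chen}. Hence
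\[
d=(\ell-1)r^\ell/\ell!+O(r^{\ell-1}).
\]
Theorem~\ref{thm:general} and Lemma~\ref{lem:k} give
\[
\varsigma(L)\le d+(r+1)\binom{r+\ell-2}{\ell-2}=d+O(r^{\ell-1}).
\]
Thus Theorem~\ref{thm:free} follows from the next result.

\begin{prp}
Let $h=\lfloor(r-1)/2\rfloor\ge\ell$. Then $\varsigma(L)\ge(\ell-1)2^\ell\binom h\ell-4h$.
\end{prp}

\begin{proof}
Lemma~\ref{lem:duality} only uses the $L^p$ bounds for $F_T(L)$, and these pass to quotient groups by transference \cite{CW}. So we may suppose that $r=2h+1$.

In our coordinates $L^\mu=|D+A^\mu(x)|^2$, where $A^\mu$ is a $1$-form on $\R^r$ with polynomial coefficients of degree less than $\ell$, and $x\cdot A^\mu(x)=0$. The linear map $\mu\mapsto A^\mu$ is injective, since $\fg_1$ generates $\fg$. By a dimension count it is onto the space of such forms. Thus every polynomial $1$-form of degree less than $\ell$ differs from some $A^\mu$ by an exact form.

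\emph{A family of magnetic fields.} Write $x=(y,z)\in\C^h\times\R$. Fix algebraically independent real numbers $\omega_1,\dots,\omega_h$, and put
\[
\alpha=\tfrac12\Imm(\bar y\cdot dy),\qquad
\mathcal E(y)=\tfrac12\sum_j\omega_j(|y_j+1|^2-1),\qquad H_*=|D+\alpha|^2 .
\]
The characteristic curve of the $2$-form $d(\alpha-\eps\mathcal E\,dz)$ through the origin is the helix $\gamma$ given by $y_j+1=e^{i\eps\omega_jz}$.

Let $\varphi=\eta^{1/2}e^{iz}\varphi_0(y,\eta z)$, with a fixed unit vector $\varphi_0\in C_c^\infty$. The norms $\|\varphi\|_{(N)}$ are bounded for $\eta\le1$, and $\|(D_z-1)\varphi\|\lesssim\eta$. We first fix $\chi$, equal to $1$ on a long interval $[0,C]$. Then we choose $\eta$, $\eps$, $1/T$ small, in this order.

There is a polynomial $\Phi_0=O(\eps)$, vanishing to second order at $0$, such that $\alpha-\eps\mathcal E\,dz+d\Phi_0$ is one of the $A^\mu$. For $\theta\in\fa^*$ with $|\theta|\le\eps$, let
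\[
\mathcal A^\theta=\alpha+\beta\,(A^\theta-\eps\mathcal E\,dz)+d\Phi_0 .
\]
With $\beta\equiv1$, the formula $A^{\mu_T(\theta)}(x)=T\mathcal A^\theta(x/T)$ defines an affine map $\mu_T$ as in Lemma~\ref{lem:duality}. By finite propagation speed, we may use instead the operator $\tilde L=|D+T\mathcal A^\theta(x/T)|^2$, where $\beta\in C_c^\infty$ equals $1$ for $|x|\le C_0+10$. Put $a^\theta=e^{-iT\tilde L}\varphi$.

\emph{Normal form.} On $\{z=0\}$, Moser's argument \cite{Mos} gives a compactly supported diffeomorphism, smooth in $\theta$, that pulls $d\mathcal A^\theta$ back to $d\alpha$. We precompose it with a translation so that it fixes $0$. We then extend it along the characteristic vector field of $d\mathcal A^\theta$ with $z$-component $1$, which is a compactly supported $O(\eps)$ perturbation of $\partial_z$.

This gives a diffeomorphism $S_\theta$ of $\R^r$ that preserves $z$ and fixes $0$. The difference $S_\theta-\mathrm{id}$ is $O(\eps)$ together with its $x$-derivatives, and its $\theta$-derivatives are bounded. The form $S_\theta^*d\mathcal A^\theta$ is closed, annihilates $\partial_z$, and restricts to $d\alpha$ on $\{z=0\}$. So it equals $d\alpha$, and
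\[
S_\theta^*\mathcal A^\theta=\alpha+d\Phi_\theta,\qquad\Phi_\theta(0)=0,\qquad d\Phi_\theta(0)=0 .
\]
The unitary operator
\[
\mathcal Uf(x)=e^{iT^2\Phi_\theta(x/T)}\,|\det S_\theta'(x/T)|^{1/2}f(TS_\theta(x/T))
\]
conjugates $\tilde L$ to
\[
H=\sum_{i,j}(D+\alpha)_i\,G^{ij}_\theta(x/T)\,(D+\alpha)_j+T^{-2}W_\theta(x/T).
\]
Here $G_\theta-\mathrm{Id}$ and $W_\theta$ are $O(\eps)$ together with their $x$-derivatives, and they have bounded $\theta$-derivatives. Thus \eqref{eq:close} holds.

The components of $D_y-\alpha$ commute with those of $D+\alpha$. Together with the components of $T^{-1}D_\theta$ they therefore form a slow set. For fixed $\varphi$ we have $\mathcal U\varphi=\varphi+O(\eps)$ in $C_c^\infty$, with bounded $\theta$-derivatives. All components of $y$ and $D$ are linear combinations of those of $D_y-\alpha$ and $D+\alpha$. So Lemma~\ref{lem:energy} shows that $\psi(\tau)=e^{-i\tau H}\mathcal U\varphi$ satisfies
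\[
\|y\psi\|\lesssim1,\qquad\|\partial_\theta^\sigma\partial_x^{\sigma'}\psi\|\lesssim T^{|\sigma|}\qquad(0\le\tau\le T),
\]
up to the required order. By the Sobolev embedding and the chain rule,
\begin{equation}\label{eq:wkb}
a^\theta(x)=e^{-iT^2\Psi(\theta,x/T)}b(\theta,x),\qquad|\partial_\theta^\sigma b|\lesssim T^{|\sigma|},
\end{equation}
where $\Psi(\theta,\cdot)=\Phi_\theta\circ S_\theta^{-1}$.

We have $[H,D_z]=O(\eps/T)$ and $i[H,z]=2D_z+O(\eps)$ from $\mathcal H^2$ to $L^2$. Duhamel's formula gives first $\|(D_z-1)\psi\|\lesssim\eta$, and then $\|(z-2T)\psi(T)\|\lesssim\eta T$. Let $0\le\zeta\le1$ be any fixed cutoff equal to $1$ near the arc $\gamma([1,3])$. Then $\int\zeta(x/T)|a^\theta(x)|^2dx\ge3/4$ for $\theta$ near $0$ and large $T$. By the choice of $\chi$, also $\|(1-\chi(\tilde L))a^\theta\|\le1/4$.

Hence $g^\theta(x)=m(\theta)\zeta(x/T)a^\theta(x)$ satisfies \eqref{eq:pairing}, for any bump function $m\geq0$ with small support near $0$. Take the supports of $m$ and $\zeta$ small. In view of \eqref{eq:wkb} and Lemmas~\ref{lem:duality} and~\ref{lem:phase}, with $\lambda=T^2$, it remains to prove that
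\begin{equation}\label{eq:rank}
\operatorname{rank}\partial_\theta^2\Psi(0,\gamma(z_0))\ge(\ell-1)2^\ell\binom h\ell-4h\qquad\text{for }1\le z_0\le3 .
\end{equation}

\emph{The Hessian.} For $v\in\fa^*$, let $\xi_v(z)=\partial_t|_{t=0}S_{tv}(0,z)\in\C^h$ be the variation of the characteristic curve. Define the quadratic form
\[
\mathcal Q(v)=\int_0^{z_0}dA^v(\xi_v,\gamma')\,dz .
\]
We claim that the Hessian agrees with $\mathcal Q$ on the subspace $\{\xi_v(z_0)=0\}$.

Write $S_\theta^{-1}\gamma(z_0)=(y(\theta),z_0)$. Let $\gamma_\theta$ be the image under $S_\theta$ of the broken line through $(0,0)$, $(0,z_0)$, $(y(\theta),z_0)$. Its endpoints do not depend on $\theta$. Since $\alpha$ vanishes along the broken line, $\Psi=\int_{\gamma_\theta}\mathcal A^\theta$. Therefore
\[
\partial_t\Psi(tv,\gamma(z_0))=\int_{\gamma_{tv}}A^v+\int d\mathcal A^{tv}(\partial_t\gamma_{tv},\gamma_{tv}').
\]
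The second integrand vanishes on the first leg, which is characteristic. If $\xi_v(z_0)=0$, then $y(tv)=O(t^2)$, so the second leg contributes $O(t^2)$. One more differentiation at $t=0$ proves the claim. The subspace has codimension at most $2h$, so \eqref{eq:rank} will follow from
\begin{equation}\label{eq:rankQ}
\operatorname{rank}\mathcal Q\ge(\ell-1)2^\ell\binom h\ell .
\end{equation}

Note that $\mathcal Q(v)$ depends only on $dA^v$. For a complex number $w$, write $w^+=w$ and $w^-=\bar w$. A \emph{signed set} $I$ is a set of $\ell$ indices in $\{1,\dots,h\}$, with a sign $s_j$ for each $j\in I$. Put $\nu_I=\sum_{j\in I}s_j\omega_j$; these numbers are nonzero and distinct. We restrict $\mathcal Q$ to the real forms
\[
\sum_I\sum_{i\in I}c_{I,i}\Bigl(\prod_{j\in I\setminus\{i\}}(y_j+1)^{s_j}\Bigr)dy_i^{s_i},
\qquad c_{-I,i}=\overline{c_{I,i}},
\]
where $-I$ has the opposite signs. These forms involve neither $z$ nor $dz$. After rescaling $z$, we may therefore compute with $\eps=1$ and with $z_0$ replaced by $t=\eps z_0$. Call the resulting form $\mathcal Q_t$. It is analytic in $t\in\R$.

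Use the rotating frame $w_j=e^{i\omega_jz}W_j$ and $(\xi_v)_j=e^{i\omega_jz}\Xi_j$. The linearized equation of the characteristics reads
\[
\Imm(\bar W\cdot\Xi')+dA^v(w,\gamma')=0\qquad\text{for all }W\in\C^h .
\]
Hence $\mathcal Q_t=-\int_0^t\Imm(\bar\Xi\cdot\Xi')\,dz$. Direct differentiation gives
\[
dA^v(w,\gamma')=i\sum_Ie^{i\nu_Iz}\sum_{j\in I}e_{I,j}W_j^{s_j},\qquad
e_{I,j}=\sum_{i\in I}s_i\omega_ic_{I,i}-\nu_Ic_{I,j}.
\]
Here $e_{-I}=-\overline{e_I}$, and $e_I$ ranges over the whole hyperplane $\sum_js_j\omega_je_{I,j}=0$ of $\C^\ell$. Comparing the coefficients of $\bar W_j$, we find $\Xi_j'=2\sum e_{I,j}e^{i\nu_Iz}$, the sum being over the $I$ that contain $j$ with the sign $-$. By orthogonality of distinct frequencies,
\[
\lim_{t\to\infty}\frac{\mathcal Q_t}{t}
=-\sum_I\frac4{\nu_I}\sum_{j\in I,\ s_j=-}|e_{I,j}|^2
=\sum_I\frac2{\nu_I}\sum_{j\in I}s_j|e_{I,j}|^2 .
\]
The Hermitian form $\sum_js_j|e_j|^2$ is nondegenerate on the hyperplane above, because $\sum_js_j\omega_j^2\ne0$. There are $2^{\ell-1}\binom h\ell$ pairs $\pm I$, and each contributes $2(\ell-1)$ to the real rank.

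Some minor of $\mathcal Q_t$ of order $(\ell-1)2^\ell\binom h\ell$ is thus not identically zero. Being analytic, it is nonzero for all small $t>0$. This proves \eqref{eq:rankQ} for small $\eps$ and all $z_0\in[1,3]$.
\end{proof}

\section{Remarks on particular groups and on the constants}

When $k\le1$, Assumption (S) with $\kappa=1$ gives the exact value $\varsigma(L)=d/2$. This happens on the Heisenberg-Reiter group $\R^{d_2\times d_1}\times\R^{d_1}\times\R^{d_2}$. Take $\fb=\R^{d_1}$, and let $\fa$ be the sum of the other two factors. If $\eta$ is the central part of $\mu$, then $|\mu_y-\mu|=|\eta|\,|y|$ for $y\in\fb$, so $\mathcal P$ can be taken to consist of the multiples of the identity. We recover \cite[Theorem 1]{HR}, for every inner product on the first layer.

Theorem~\ref{thm:general} applies to every nonabelian stratified group. If $\kappa$ is the least integer for which $\fg_{\ge\kappa+1}$ is abelian, it gives $\varsigma(L)<(3\kappa+1)d/2$. By Proposition~\ref{prp:split}, the factor $(3\kappa+1)/2$ cannot be lowered below $\kappa+1/2$.

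In particular, the best constant in Theorem~\ref{thm:meta} lies between $3/2$ and $2$. We have determined it for semidirect products of two abelian groups, but we do not know its value for the class of all metabelian groups.

\end{document}
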